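\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\def\R{{\mathbb R}}
\def\HH{{\mathcal H}}
\def\eps{\varepsilon}

\title[Flatness of nonlocal minimal cones]{Flatness of nonlocal minimal cones\\ in dimensions $3$ and $4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every $s$-minimal cone in $\R^3$ is a half-space, for all $s\in(0,1)$, and that the same is true in $\R^4$ for $s\in(0,3/4]$. Both results also hold for stable cones that are smooth away from the vertex. It follows that the singular set of a nonlocal minimal surface in $\R^n$ has Hausdorff dimension at most $n-4$, and at most $n-5$ if $s\le 3/4$.
\end{abstract}

\maketitle

\section{Introduction}

Let $s\in(0,1)$. Caffarelli, Roquejoffre and Savin~\cite{CRS} defined the $s$-perimeter of a measurable set $E$ in an open set $U\subset\R^n$ as
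$$
{\rm Per}_s(E,U):=\iint_{(E\times E^c)\setminus(U^c\times U^c)}\frac{dX\,dY}{|X-Y|^{n+s}}.
$$
The set $E$ is called {\it $s$-minimal} in $U$ if this quantity is finite and cannot be lowered by changing $E$ inside $U$. An {\it $s$-minimal cone} is a set which is invariant under dilations and $s$-minimal in every ball. We always assume that $E$ and $E^c$ have positive measure.

The theory of~\cite{CRS} reduces the interior regularity of $s$-minimal sets to the classification of these cones. Savin and Valdinoci~\cite{SV} proved that they are flat in $\R^2$, and this has remained the only dimension in which flatness is known for every $s$. In higher dimensions, flatness is known only for $s$ near $0$ or $1$. Caffarelli and Valdinoci~\cite{CV} obtained it for $n\le7$ and $s$ close to $1$. Their result was extended to stable cones in~\cite{CCS} for $n=3$, in~\cite{CDSV} for $n=4$, and in~\cite{DSTV} for $3\le n\le7$. Recently Tsiamis~\cite{T} treated $n=3$ and $s$ close to $0$ by a compactness argument, and left the case $n=4$ open for small $s$.

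Here we settle the three-dimensional problem, and the four-dimensional one in an explicit range.

\begin{theorem}\label{THM}
Assume that
\begin{equation}\label{range}
n=3\ \mbox{ and }\ 0<s<1,\qquad\mbox{or}\qquad n=4\ \mbox{ and }\ 0<s\le 3/4.
\end{equation}
Then every $s$-minimal cone in $\R^n$ is a half-space.
\end{theorem}

We deduce this from a statement about stable cones. Let $E$ be an open cone which is a smooth domain away from the origin, with exterior unit normal $\nu$. We call $E$ {\it stable} if
\begin{equation}\label{EL}
{\rm p.v.}\int_{\R^n}\frac{\chi_{E^c}(Y)-\chi_E(Y)}{|X-Y|^{n+s}}\,dY=0
\qquad\mbox{for all }X\in\partial E\setminus\{0\},
\end{equation}
and if, for every Lipschitz function $\zeta$ with compact support in $\partial E\setminus\{0\}$,
\begin{equation}\label{ST}
\iint_{\partial E\times\partial E}\frac{(1-\nu_X\cdot\nu_Y)\,\zeta(X)^2}{|X-Y|^{n+s}}
\le\frac12\iint_{\partial E\times\partial E}\frac{(\zeta(X)-\zeta(Y))^2}{|X-Y|^{n+s}}.
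\end{equation}
These conditions say that, under deformations supported away from the origin, the first variation of the $s$-perimeter is zero and the second variation is nonnegative (see~\cite{DPW,FFMMM,CCS}).

\begin{theorem}\label{THM2}
If~\eqref{range} holds, every stable cone in $\R^n$ is a half-space.
\end{theorem}

To state some consequences, we set $n_s:=4$ for $s\le3/4$ and $n_s:=3$ for $s>3/4$. Theorem~\ref{THM}, the dimension reduction of~\cite{CRS} and the higher regularity of~\cite{BFV,FV} give the following.

\begin{corollary}\label{COR}
Let $E$ be $s$-minimal in $U\subset\R^n$. If $n\le n_s$, then $\partial E\cap U$ is a $C^\infty$ hypersurface. If $n>n_s$, it is $C^\infty$ outside a relatively closed set of Hausdorff dimension at most $n-n_s-1$.
\end{corollary}

By~\cite{FV}, if all $s$-minimal cones in $\R^n$ are flat, then so are all entire $s$-minimal graphs in $\R^{n+1}$. By~\cite{CCS2}, if stable cones are flat in the dimensions $3,\dots,n$, then stable solutions of the fractional Allen--Cahn equation in $\R^n$ are one-dimensional. Hence we also have:

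\begin{corollary}\label{COR2}
Let $3\le n\le n_s$. A function on $\R^n$ whose subgraph is $s$-minimal in every ball of $\R^{n+1}$ is affine.

A stable solution $u:\R^n\to(-1,1)$ of $(-\Delta)^{s/2}u=u-u^3$ depends on only one Euclidean variable.
\end{corollary}

Singular $s$-minimal cones exist in $\R^7$ for small $s$ (see~\cite{P}) and in $\R^8$ for all $s$ (see~\cite{PW}), while the nonlocal Lawson cones of~\cite{DPW} are unstable for $3\le n\le6$ (see~\cite{GQWZ}). It is therefore natural to conjecture that Theorem~\ref{THM} holds for all $n\le6$ and all $s$. We do not prove this. In particular, for $n=4$ we leave open the values of $s$ between $3/4$ and the neighborhood of $1$ covered by~\cite{CV,CDSV}.

The proof of Theorem~\ref{THM2} goes as follows. Let $V$ be the integral of $\nu$ over the link of the cone. We use~\eqref{ST} with a function whose angular part is $(1-\lambda V\cdot\nu)^+$, for a constant $\lambda>0$. If $E$ is not flat, this produces a point of the link at which the nonlocal curvature is bounded from above in terms of $V\cdot\nu$. A calibration gives a lower bound in terms of the same quantity, valid at every boundary point of every smooth subset of the sphere. Under~\eqref{range} the two bounds are incompatible.

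The reduction of~\eqref{ST} to the link by means of the Hardy weight comes from~\cite{DPW,CCS}, and we use it in the form given in~\cite{T}, which also contains a pinching theorem for links with almost constant normal. Testing stability with a function of the normal is a classical idea, see~\cite{SS}. Our calibration is a variant of the reflection field in H\'elein's proof of the isoperimetric inequality~\cite{H}.

Section~\ref{S1} contains the upper bound, Section~\ref{S2} some estimates on two kernels, and Section~\ref{S3} the lower bound. The theorems are proved in Section~\ref{S4}.

\section{Stability estimates}\label{S1}

{\bf Notation.}
From now on $n\in\{3,4\}$, and
$$
k:=n-2,\qquad q:=\frac{n+s}2,\qquad \beta:=\frac{n-2-s}2\in(0,1).
$$
Euler's functions are denoted by $\Gamma$ and $B$.

The link of $E$ is $\Sigma:=\partial E\cap S^{n-1}$. It is a nonempty compact manifold of dimension $k$, possibly disconnected. Its points are denoted by $x,y$, and the value of a function $\psi$ at $x$ by $\psi_x$. Integrals over $\Sigma$ are taken with respect to $\HH^k/|S^k|$, so an equator has mass $1$.

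For $t\in\R$ and $c\in[-1,1)$ we let
$$
P(t,c):=\frac1Z(\cosh t-c)^{-q},\qquad Z:=\int_\R(\cosh t)^{-q}\,dt,
$$
and we define
$$
K(c):=\int_\R P(t,c)\,dt,\qquad D(c):=\int_\R(\cosh\beta t-1)\,P(t,c)\,dt,\qquad d:=D(-1).
$$
The kernels $K$ and $D$ are positive, smooth and increasing, and $K(0)=1$. Since $\cosh t-c$ is comparable to $t^2+1-c$ for $|t|\le1$,
\begin{equation}\label{size}
(1-c)K(c)+D(c)\le C(1-c)^{-(k-1+s)/2}.
\end{equation}
In integrals over $\Sigma$, kernels are evaluated at $c=x\cdot y=1-|x-y|^2/2$. By~\eqref{size}, both $D$ and $|x-y|^2K$ are integrable in $y$, uniformly in $x$.

Given $x\in\Sigma$ and a kernel $G$, we write
$$
N_x[G]:=\int_\Sigma(1-\nu_x\cdot\nu_y)\,G\,dy,\qquad
T_x[G]:=\int_\Sigma\nu_x\cdot\nu_y\,G\,dy.
$$
Finally,
$$
V:=\int_\Sigma\nu_y\,dy,\qquad z_x:=V\cdot\nu_x=T_x[1].
$$

\medskip

The first lemma transfers~\eqref{EL} and~\eqref{ST} to the link. It is known (see~\cite{DPW,CC,T}), and we prove it for completeness.

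\begin{lemma}\label{L1}
If $E$ is a stable cone and $\psi$ is Lipschitz on $\Sigma$, then
\begin{equation}\label{jac}
\frac12\iint(\psi_x-\psi_y)(\nu_x-\nu_y)(K+D)=\int N_x[K+D]\,\psi_x\,\nu_x
\end{equation}
and
\begin{equation}\label{st}
\int N_x[K+D]\,\psi_x^2\le\frac12\iint(\psi_x-\psi_y)^2(K+D)+\iint\psi_x\psi_y\,D.
\end{equation}
\end{lemma}

\begin{proof}
Let $J_\eps(X):=(|X|^2+\eps^2)^{-q}$ and $H_\eps:=J_\eps*(\chi_{E^c}-\chi_E)$. Subtracting the contribution of the tangent half-space, which is zero, we see from~\eqref{EL} that on $\partial E\setminus\{0\}$ the functions $H_\eps$ are locally uniformly bounded and tend to $0$ as $\eps\to0$. The tangential gradient of $H_\eps$ at $X\in\partial E\setminus\{0\}$ is
$$
2\int_{\partial E}\big[(\nu_Y-\nu_X)+(1-\nu_X\cdot\nu_Y)\nu_X\big]J_\eps(X-Y)\,d\HH^{n-1}_Y.
$$
Its integral against a function $\zeta$ as in~\eqref{ST} tends to $0$, by an integration by parts. We symmetrize the first term and let $\eps\to0$, obtaining
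\begin{equation}\label{jac0}
\frac12\iint\frac{(\zeta(X)-\zeta(Y))(\nu_X-\nu_Y)}{|X-Y|^{n+s}}
=\iint\frac{(1-\nu_X\cdot\nu_Y)\,\zeta(X)\,\nu_X}{|X-Y|^{n+s}}.
\end{equation}

In the coordinates $X=e^tx$, $Y=e^uy$, the measure $|X-Y|^{-n-s}d\HH^{n-1}_Xd\HH^{n-1}_Y$ is a constant multiple of
$$
e^{\beta(t+u)}P(t-u,x\cdot y)\,dt\,du\,dx\,dy.
$$
Also, $\int e^{\pm\beta t}P\,dt=K+D$. Fix $\eta\in C_0^\infty(\R)$ with $\int\eta^2=1$. Taking $\zeta=e^{-2\beta t}\eta(t)^2\psi_x$ in~\eqref{jac0} and integrating first in $t$ and $u$, we find~\eqref{jac}.

In the same way, the choice $\zeta=e^{-\beta t}\eta(t)\psi_x$ in~\eqref{ST} gives~\eqref{st} with the additional term
$$
\iint\psi_x\psi_y\int_\R r(t)P(t,x\cdot y)\,dt,\qquad
r(t):=\frac12\int_\R\big(\eta(u+t)-\eta(u)\big)^2du,
$$
on the right. We have $0\le r(t)\le\frac12t^2\|\eta'\|_2^2\le\beta^{-2}\|\eta'\|_2^2(\cosh\beta t-1)$. Since $D$ is integrable and $\|\eta'\|_2$ can be taken arbitrarily small, \eqref{st} follows.
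\end{proof}

The next lemma contains everything that we need from stability.

\begin{lemma}\label{L2}
Let $E$ be a stable cone which is not a half-space, and let $\lambda>0$. Then there is $x\in\Sigma$ such that $z=z_x$ satisfies $\lambda z<1$ and
\begin{equation}\label{key}
N_x\big[K+\lambda z(D-d)\big]\le(1-\lambda z)\,T_x[D].
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell_x:=1-\lambda V\cdot\nu_x$, and write $\ell=\psi-\ell^-$, where $\psi$ and $\ell^-$ are the positive and negative parts of $\ell$.

First, $\psi\not\equiv0$. Indeed, \eqref{jac} applied to the constant function gives
$$\int N_x[K+D]\,z_x=0.$$
If $z_x\ge1/\lambda$ everywhere, then $N_x[K+D]\equiv0$. So $\nu$ is constant and $E$ is a half-space, which we have excluded.

Now we take the scalar product of~\eqref{jac} with $-\lambda V$. As $\psi(\ell-1)=\psi^2-\psi$, we get
$$
\frac12\iint(\psi_x-\psi_y)(\ell_x-\ell_y)(K+D)=\int N_x[K+D]\,(\psi_x^2-\psi_x).
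$$
Moreover,
$$
(\psi_x-\psi_y)(\ell_x-\ell_y)=(\psi_x-\psi_y)^2+\psi_x\ell^-_y+\psi_y\ell^-_x.
$$
We insert these identities in~\eqref{st}, and then use $D\ge d$ and $2\psi_x\psi_y\le\psi_x^2+\psi_y^2$:
\begin{align*}
\int N_x[K+D]\,\psi_x&\le\iint\psi_x\psi_y\,D-\iint\psi_x\ell^-_y\,(K+D)\\
&\le\iint\psi_x\psi_y\,(D-d)+d\iint\psi_x\ell_y\\
&\le\int\psi_x^2\,\big(N_x[D-d]+T_x[D-d]\big)+d\iint\psi_x\ell_y.
\end{align*}
For every $x\in\Sigma$, the mass of $\Sigma$ equals $N_x[1]+z_x$, and $|V|\ge|z_x|$. Therefore
$$
\int\ell_y\,dy=N_x[1]+z_x-\lambda|V|^2\le N_x[1]+\ell_x\,T_x[1].
$$
Altogether,
$$
\int\psi_x\,\Big(N_x\big[K+(1-\psi_x)(D-d)\big]-\psi_x\,T_x[D]\Big)\le0.
$$
The expression in parentheses is thus nonpositive at some point where $\psi_x>0$. At this point $\psi_x=1-\lambda z_x$, and~\eqref{key} holds.
\end{proof}

\section{Kernel estimates}\label{S2}

This section does not involve the set $E$. We will use the formula
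\begin{equation}\label{beta}
\int_\R\frac{\cosh\gamma t}{(\cosh t)^p}\,dt=2^{p-1}B\Big(\frac{p+\gamma}2,\frac{p-\gamma}2\Big),\qquad p>|\gamma|.
\end{equation}
Let $\Lambda$ be the mean value of $D(e_1\cdot y)$ for $y\in S^k$. Polar coordinates in $\R^{n-1}$ give the first equality in
$$
2^{-q}Z\,|S^k|\,\Lambda=\int_{\{|Y|<1\}}\frac{(|Y|^{-\beta}-1)^2}{|e_1-Y|^{n+s}}\,dY
=\pi^{\frac{n-1}2}\,\frac{|\Gamma(-\frac{1+s}2)|\,\Gamma(q/2)^2}{\Gamma(q)\,\Gamma(\beta/2)^2}.
$$
The second one is the known evaluation of the sharp constant in the fractional Hardy inequality of order $(1+s)/2$ in $\R^{n-1}$, see~\cite{FS}. Computing $Z$ from~\eqref{beta}, we obtain
\begin{equation}\label{Lam}
\Lambda=\frac{\Gamma(\frac{n-1}2)\,|\Gamma(-\frac{1+s}2)|}{\Gamma(\beta/2)^2}.
\end{equation}

\begin{lemma}\label{L3}
On $[-1,1)$ we have
\begin{equation}\label{logK}
q-\frac12\le\frac{(1-c)K'}{K}\le q-\frac38
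\end{equation}
and
\begin{equation}\label{DK}
0\le D-d\le\vartheta\beta^2K.
\end{equation}
One can always take $\vartheta=1/2$. One can take $\vartheta=0.29$ if $q\ge2$, and $\vartheta=0.26$ if $q\ge9/4$.
\end{lemma}

\begin{proof}
Integrating the $t$-derivative of $\tanh(t/2)P$ over $\R$, we find
$$
\int\frac{P}{\cosh t+1}\,dt=q\int\frac{\cosh t-1}{\cosh t-c}\,P\,dt=qK-(1-c)K'.
$$
So $(1-c)K'/K=q-\theta(c)$, where $\theta(c)$ is the mean of $(\cosh t+1)^{-1}$ with respect to the weight $P(\cdot,c)$. Clearly $\theta\le1/2$. Both $(\cosh t+1)^{-1}$ and $P(t,c)/P(t,-1)$ are nonincreasing in $|t|$, so $\theta(c)\ge\theta(-1)$ by Chebyshev's integral inequality. At $c=-1$ the identity above reads $\theta=q(1-2\theta)$. Hence $\theta(-1)=q/(2q+1)\ge3/8$, because $q\ge3/2$. This proves~\eqref{logK}.

Next we claim that
\begin{equation}\label{rq}
1-r^q\le\vartheta\Big(\frac qr-1\Big)\qquad\mbox{for }0<r\le1.
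\end{equation}
After division by $q$, the left side is nonincreasing in $q$ and the right side is increasing. So it suffices to consider $(q,\vartheta)=(\frac32,\frac12)$, $(2,0.29)$ and $(\frac94,0.26)$. Inequality~\eqref{rq} means $(1+\vartheta)r-r^{q+1}\le q\vartheta$. Maximizing in $r$, we see that it holds if
$$
\Big(\frac{1+\vartheta}{1+q}\Big)^{1+1/q}\le\vartheta.
$$
In the three cases the left side is less than $0.43$, $0.283$ and $0.255$, which proves the claim.

We apply~\eqref{rq} with $r=(\cosh t-c)/(\cosh t+1)$. Since $\beta\le1$, we have $\cosh\beta t-1\le\beta^2(\cosh t-1)$, and so
$$
D-d=\int(\cosh\beta t-1)(1-r^q)P\,dt
\le\vartheta\beta^2\int\Big(\frac{q\sinh^2t}{\cosh t-c}-\cosh t+1\Big)P\,dt.
$$
The last integrand is $P-\partial_t(P\sinh t)$, whose integral is $K$.
\end{proof}

When $n=4$ we also need the two constants
$$
\delta:=D(0),\qquad
\tau:=\frac12\int_0^1\big(D(c)-D(-c)\big)\,dc=\Lambda-\int_{-1}^0D\,dc.
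$$

\begin{lemma}\label{L4}
Let $n=4$ and $s\le3/4$. Then
\begin{equation}\label{Dd}
\delta\le0.571,\qquad D-d\le0.744\,\delta K,
\end{equation}
and for every $z\in[0,1]$
\begin{equation}\label{tau}
\tau+\delta z\le
\begin{cases}
\max\{0.571(1+z),\ 0.68+0.25z\}&\mbox{if }s\le1/2,\\
0.84+0.14z&\mbox{if }1/2<s\le3/4.
\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
All the quantities involved are defined and continuous for $s\in[0,1)$. Put $p:=q-1=1+s/2$. We have
$$
\int_{-1}^0D\,dc=\frac1{pZ}\int_\R(\cosh\beta t-1)\Big((\cosh t)^{-p}-\big(2\cosh^2(t/2)\big)^{-p}\Big)\,dt.
$$
Hence, by~\eqref{beta} (and by continuity at $s=0$),
$$
\int_{-1}^0D\,dc=\frac{\frac1{1+s}+B(p,p)-\frac12B(\frac p2,\frac p2)}{p\,B(\frac q2,\frac q2)},
\qquad
\delta=\frac{\Gamma(\frac32)\,\Gamma(\frac{1+s}2)}{\Gamma(q/2)^2}-1.
$$
These formulas and~\eqref{Lam} give the following values, rounded to four decimals in the last two rows:
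$$
\begin{array}{c|cccc}
s&\Lambda&\int_{-1}^0D&\tau&\delta\\[2pt]\hline
0&1&2-\pi/2&\pi/2-1&\pi/2-1\\
1/2&0.7624&0.1528&0.6096&0.2245\\
3/4&0.9289&0.0891&0.8398&0.1370
\end{array}
$$
We pass to the other values of $s$ by monotonicity and convexity. The function
\begin{equation}\label{ch}
\frac{\cosh\beta t-1}{\beta^2}=\int_0^{|t|}(|t|-r)\cosh\beta r\,dr
\end{equation}
is increasing in $\beta$ and in $|t|$, and $\delta/\beta^2$ is its mean with respect to the weight $(\cosh t)^{-q}$. As $s$ grows, $\beta$ decreases and $q$ increases, so $\delta/\beta^2$ decreases, again by Chebyshev's inequality. Thus $\delta\le\pi/2-1<0.571$. Also, $\delta\ge0.39\beta^2$ for $s\le1/2$, and $\delta\ge0.35\beta^2$ for $s\le3/4$. Since $0.29/0.39$ and $0.26/0.35$ are less than $0.744$, we obtain~\eqref{Dd} from~\eqref{DK}.

Now fix $z\in[0,1]$ and let $f(s):=\tau+\delta z$. We claim that $f/(q\beta)^2$ is log-convex in $s$. By~\eqref{beta}, $1/Z=\frac q{2\pi}\int(\cosh t)^{-q-1}dt$. So $f/(q\beta)^2$ is the product of $\frac1{2\pi}\int(\cosh t)^{-q-1}dt$ and
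$$
\int_\R\frac{\cosh\beta t-1}{\beta^2}
\left(\frac12\int_0^1\!\!\int_{-c}^c(\cosh t-u)^{-q-1}\,du\,dc+\frac zq\,(\cosh t)^{-q}\right)dt.
$$
The claim follows from~\eqref{ch}, since $q$ and $\beta$ are affine in $s$ and log-convexity is preserved by sums, products and integrals.

The function $\varphi(s):=2\log(q\beta)$ is concave. Let $l$ be its tangent line at $s_0\in\{0,3/4\}$. Then $fe^{l-\varphi}$ is log-convex, lies above $f$, and equals $f$ at $s_0$. The value of $l-\varphi$ at $s=1/2$ is $2\log\frac{32}{27}-\frac14$ if $s_0=0$, and $2\log\frac{95}{108}+\frac{28}{95}$ if $s_0=3/4$. Both numbers are less than $\log1.1$. Consequently
$$
f(s)\le\max\{f(s_0),\ 1.1f(1/2)\}\qquad\mbox{for $s$ between $s_0$ and $1/2$,}
$$
and~\eqref{tau} follows from the table.
\end{proof}

\section{Geometric estimates}\label{S3}

In this section $E$ is any cone with smooth link; we use neither~\eqref{EL} nor~\eqref{ST}. We fix $x\in\Sigma$ and write $e:=\nu_x$ and $z:=z_x$.

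The points $y\ne\pm x$ of $S^{n-1}$ are parametrized by
$$
y=cx+\sqrt{1-c^2}\,w,\qquad c\in(-1,1),\quad w\in S^k\subset x^\perp,
$$
and the volume element is $(1-c^2)^{(k-1)/2}dc\,dw$. Let $v_k$ be the volume of the unit ball of $\R^k$, so that $\int_{S^k}(e\cdot w)^\pm\,dw=v_k$. We define
$$
m(c):=-\frac1{v_k}\int_{S^k}(e\cdot w)\,\chi_E\big(cx+\sqrt{1-c^2}\,w\big)\,dw.
$$
For the half-space $\{e\cdot Y<0\}$ we have $m\equiv1$. In general, since this half-space is tangent to $E$ at $x$,
\begin{equation}\label{m}
|m|\le1,\qquad\lim_{c\to1}m(c)=1.
\end{equation}
We also set
$$
\omega(c):=\frac{v_k}{|S^k|}(1-c^2)^{k/2},\qquad W(c):=(k+1)\int_{-1}^c\omega.
$$
Thus $\omega=\frac1\pi\sqrt{1-c^2}$ if $n=3$ and $\omega=\frac14(1-c^2)$ if $n=4$. In both cases $W(1)=1$.

The next lemma controls all the terms of~\eqref{key} by means of $m$.

\begin{lemma}\label{L5}
We have
\begin{equation}\label{Tm}
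z=\int_{-1}^1W'm\,dc,\qquad T_x[D]=\int_{-1}^1\Big(D+\frac{cD'}{k+1}\Big)W'm\,dc.
\end{equation}
In particular $|z|\le1$. Moreover, let $\Phi$ be a Lipschitz function and $h$ a bounded Borel function on $[-1,1]$ such that, in $(-1,1)$,
\begin{equation}\label{adm}
0\le h\le K,\qquad-(1-c)\,\omega K\le\Phi\le(1+c)\,\omega K.
\end{equation}
Then
\begin{equation}\label{cal}
N_x[K]\ge\int_{-1}^1\Phi'\,(1-m)\,dc-\int_{-1}^1\frac{2k\,\omega}{1-c^2}\,h\,m\,dc.
\end{equation}
\end{lemma}

\begin{proof}
For $y\in\Sigma\setminus\{\pm x\}$ we put
$$
b:=\frac{(e\cdot y)(x\cdot\nu_y)}{1-c^2},\qquad a:=e\cdot\nu_y+cb.
$$
Let $F=F(c)$ be Lipschitz, with compact support in $(-1,1)$. Consider the vector fields $Fe$ and $F\,(e\cdot y)\,x/(1-c^2)$ on $S^{n-1}$. Using $e\cdot x=0$ and $\nabla_{S^{n-1}}c=x-cy$, we find that the divergences of their tangential parts are, respectively,
$$
-(e\cdot y)\big(cF'+(k+1)F\big)\qquad\mbox{and}\qquad
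(e\cdot y)\Big(F'-\frac{kcF}{1-c^2}\Big)=(e\cdot y)\frac{(\omega F)'}{\omega}.
$$
The divergence theorem in $E\cap S^{n-1}$ then gives
\begin{align}
\int_\Sigma F\,e\cdot\nu_y\,dy&=\int_{-1}^1\big(cF'+(k+1)F\big)\,\omega\,m\,dc,\label{i1}\\
\int_\Sigma F\,b\,dy&=-\int_{-1}^1(\omega F)'\,m\,dc=\int_{-1}^1(\omega F)'\,(1-m)\,dc.\label{i2}
\end{align}
Adding to~\eqref{i1} the first identity of~\eqref{i2} for $cF$, we get
\begin{equation}\label{i3}
\int_\Sigma F\,a\,dy=\int_{-1}^1\frac{k\,\omega}{1-c^2}\,F\,m\,dc.
\end{equation}

Let $\eta_\eps(c)\in[0,1]$ be a cutoff with compact support in $(-1,1)$, equal to $1$ for $|c|\le1-\eps$, and with $|\eta_\eps'|\le2/\eps$. By~\eqref{size} and the bound $0\le D'\le qD/(1-c)$, the function $\omega D'$ is integrable and $\omega D\to0$ at $\pm1$. So~\eqref{Tm} follows from~\eqref{i1} with $F=\eta_\eps$ and $F=\eta_\eps D$, as $\eps\to0$.

Next we show that
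\begin{equation}\label{ab}
|a|+|b|\le1.
\end{equation}
The unit vector $v:=(x-cy)/\sqrt{1-c^2}$ lies in the plane spanned by $x$ and $w$, and $e':=e-(e\cdot w)w$ is orthogonal to this plane. Hence $e'\pm(e\cdot w)v$ are unit vectors. From $y\cdot\nu_y=0$ we obtain $b=(e\cdot w)(v\cdot\nu_y)$ and $w\cdot\nu_y=-c\,v\cdot\nu_y$, so that $a=e'\cdot\nu_y$. Thus $|a\pm b|\le1$, which is~\eqref{ab}. In particular~\eqref{i3} is an identity between finite measures on $(-1,1)$, and it extends to all bounded Borel functions.

Finally, let $F:=\eta_\eps\Phi/\omega$. By~\eqref{adm} we have $|K-2h|\le K$ and $|F-cK|\le K$. So~\eqref{ab} gives $K\ge(K-2h)a+(F-cK)b$, that is,
$$
(1-e\cdot\nu_y)\,K\ge Fb-2ha.
$$
We integrate over $\Sigma$ and use~\eqref{i2} and~\eqref{i3}. This yields~\eqref{cal} with $\eta_\eps\Phi$ in place of $\Phi$. The term $\int\eta_\eps'\Phi\,(1-m)\,dc$ tends to $0$ with $\eps$, because of~\eqref{m} and because~\eqref{adm} forces $\Phi(-1)=0$.
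\end{proof}

We now choose $\Phi$ and $h$ in each of the two dimensions.

\begin{corollary}\label{C3}
If $n=3$, then
$$
T_x[D]\le\Lambda\qquad\mbox{and}\qquad N_x[K]\ge\frac34K(-1)\,(1-z).
$$
\end{corollary}

\begin{proof}
For $c<0$ we have $|c|D'\le q|c|D/(1-c)\le D$. So $D+cD'/2\ge0$ on the whole interval, and the second integral in~\eqref{Tm} is largest when $m\equiv1$. This is the case of a half-space, for which $T_x[D]=\Lambda$.

By~\eqref{logK}, the function $\sqrt{1-c}\,K$ is increasing. Also, $W\le\frac{4\sqrt2}{3\pi}(1+c)^{3/2}$. Therefore
$$
(1+c)\,\omega K\ge\frac{\sqrt2}\pi(1+c)^{3/2}K(-1)\ge\frac34K(-1)\,W,
$$
and we can apply~\eqref{cal} with $\Phi=\frac34K(-1)W$ and $h=0$.
\end{proof}

\begin{corollary}\label{C4}
Let $n=4$ and $s\le3/4$. Set $\mu:=1.28$, and set $A:=0.844$ if $s\le1/2$ and $A:=0.864$ if $s>1/2$. Then
$$
T_x[D]\le\tau+\delta z\qquad\mbox{and}\qquad N_x[K]\ge A-\mu z.
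$$
\end{corollary}

\begin{proof}
The function $\widetilde D:=D+cD'/3$ is increasing. Indeed, $3\widetilde D'=4D'+cD''$ and $0\le D''\le(q+1)D'/(1-c)$. Since $\widetilde D(0)=\delta$ and $W'$ is even, \eqref{Tm} gives
$$
T_x[D]-\delta z=\int_{-1}^1(\widetilde D-\delta)\,W'm\,dc\le\int_{-1}^1\widetilde D\,W'\,{\rm sgn}(c)\,dc=\tau.
$$
In the last step we used the identity $\widetilde DW'=(c\,\omega D)'+D/2$.

For the second estimate, we let $M:=\mu-A<1/2$ and
$$
L(c):=\min\Big\{\frac{1+c}{2(1-c)},\,M\Big\},\qquad h:=L',\qquad\Phi:=\mu W-L,
$$
where $L'$ is the right derivative. Once~\eqref{adm} is checked, \eqref{cal} gives
$$
N_x[K]\ge\int_{-1}^1(\mu W'-h)(1-m)\,dc-\int_{-1}^1hm\,dc=\mu(1-z)-M=A-\mu z.
$$

To check~\eqref{adm}, we note that $W=\frac14(1+c)^2(2-c)$. Also, by~\eqref{logK}, $K(0)=1$ and $q\le19/8$,
\begin{equation}\label{K4}
K\ge(1-c)^{-2}\ \mbox{ for }c\le0,\qquad K\ge(1-c)^{-(3+s)/2}\ \mbox{ for }c\ge0.
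\end{equation}
The function $h$ equals $(1-c)^{-2}$ on a subinterval of $[-1,0)$ and vanishes elsewhere, so $0\le h\le K$. For $c\ge0$ we have $\Phi\ge\mu/2-M>0$, while for $c\le0$
$$
L-(1-c)\,\omega K\le\frac{1+c}{2(1-c)}-\frac{1+c}4=\frac{(1+c)^2}{4(1-c)}\le\mu W.
$$
This proves the lower bound for $\Phi$. The upper bound amounts to $g\le L$, where
$$
g:=\mu W-(1+c)\,\omega K=\tfrac14(1+c)^2\big(\mu(2-c)-(1-c)K\big).
$$

We first show that $g\le M$. By~\eqref{K4} and convexity, $(1-c)K\ge1+\kappa c$. Here $\kappa=1$ for $c\le0$, while for $c\ge0$ we take $\kappa=1/2$ if $s\le1/2$ and $\kappa=3/4$ if $s>1/2$. Maximizing the resulting cubic over $c\ge-1$, we find
$$
g\le\frac{(3\mu+\kappa-1)^3}{27(\mu+\kappa)^2}.
$$
For $\kappa=1$, $\frac12$, $\frac34$ this is less than $0.404$, $0.436$, $0.416$, respectively. So $g\le M$ in all cases.

As $L=M$ for $c\ge0$, it remains to prove that $g\le\frac{1+c}{2(1-c)}$ for $c\le0$. By~\eqref{K4} it suffices that $\mu(2-c)(1-c^2)\le3+c$. With $u=-c\ge0$, this reads
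$$
32u^3+64u^2-57u+11\ge0.
$$
Since $u^3\ge\frac u3-\frac2{27}$, the left side is at least $64u^2-\frac{139}3u+\frac{233}{27}$, which has negative discriminant.
\end{proof}

\section{Proof of Theorems~\ref{THM} and~\ref{THM2}}\label{S4}

\begin{proof}[Proof of Theorem~\ref{THM2} for $n=3$]
Suppose that $E$ is stable and is not a half-space. Let $x$ be the point given by Lemma~\ref{L2} with $\lambda=1$, so that $-1\le z<1$. Since $\beta<1/2$, \eqref{DK} gives $K+z(D-d)\ge\frac78K$. We combine~\eqref{key} with Corollary~\ref{C3} and divide by $1-z$, obtaining
\begin{equation}\label{end3}
\frac{21}{32}\,K(-1)\le\Lambda.
\end{equation}
Here $q=2-\beta$, so~\eqref{logK} implies $K(-1)\ge2^{3/8-q}=2^{\beta-13/8}$. On the other hand, by~\eqref{Lam} and the duplication formula,
$$
\Lambda=\frac{\Gamma(\beta)}{(1-\beta)\,\Gamma(\beta/2)^2}
=\frac{2^{\beta-1}}{(1-\beta)\,B(\frac\beta2,\frac12)}\le\frac{2^\beta}5,
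$$
because $1-\beta\ge1/2$ and
$$
B\big(\tfrac\beta2,\tfrac12\big)\ge\int_0^1u^{-3/4}(1-u)^{-1/2}\,du
\ge\int_0^1\big(u^{-3/4}+(1-u)^{-1/2}-1\big)\,du=5.
$$
Since $\frac{21}{32}\,2^{-13/8}>0.21>\frac15$, these bounds contradict~\eqref{end3}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM2} for $n=4$]
Suppose again that $E$ is stable and is not a half-space. We apply Lemma~\ref{L2} with $\lambda=1.55$, and take $A$ and $\mu$ as in Corollary~\ref{C4}.

If $z\ge0$, then~\eqref{key} and Corollary~\ref{C4} give
$$
A-\mu z-(1-\lambda z)(\tau+\delta z)\le0.
$$
Since $1-\lambda z>0$, we may insert~\eqref{tau}. It follows that one of the numbers
\begin{gather*}
0.273-0.96595\,z+0.88505\,z^2,\qquad0.164-0.476\,z+0.3875\,z^2,\\
0.024-0.118\,z+0.217\,z^2
\end{gather*}
is nonpositive (one of the first two if $s\le1/2$, the third otherwise). This is impossible, as all three polynomials have negative discriminant.

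Hence $z=-u$ with $0<u\le1$. By~\eqref{Dd},
$$K+\lambda z(D-d)\ge(1-0.744\,\lambda\delta u)K,$$
and the factor on the right is positive. So~\eqref{key} and Corollary~\ref{C4} give
$$
(1-0.744\,\lambda\delta u)(A+\mu u)\le(1+\lambda u)(\tau-\delta u).
$$
We have $0.744\,\lambda A<1$ and $0.744\,\mu<1$, and thus $0.744\,\lambda(A+\mu u)\le1+\lambda u$. We conclude that
\begin{equation}\label{end4}
A+\mu u\le(1+\lambda u)\,\tau.
\end{equation}
By~\eqref{tau}, either $A=0.844$ and $\tau\le0.68$, or $A=0.864$ and $\tau\le0.84$. In both cases $A>\tau$ and $A+\mu>(1+\lambda)\tau$. Since both sides of~\eqref{end4} are affine in $u$, it fails for every $u\in[0,1]$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM}]
By the dimension reduction in Section~10 of~\cite{CRS}, if all $s$-minimal cones in $\R^{n-1}$ are half-spaces, then the boundary of an $s$-minimal cone $E\subset\R^n$ is $C^{1,\alpha}$ away from the origin. It is then $C^\infty$ there, by~\cite{BFV,FV}. Being a minimizer, $E$ satisfies~\eqref{EL} and~\eqref{ST}, so it is a stable cone.

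For $n=3$ the assumption on $\R^{n-1}$ is the theorem of~\cite{SV}, and Theorem~\ref{THM2} shows that $E$ is a half-space. This in turn supplies the assumption for $n=4$, and a second application of Theorem~\ref{THM2} finishes the proof.
\end{proof}

\end{document}
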